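\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title[Simple spectrum and minimal self-joinings]{Simple spectrum and minimal self-joinings without rank one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that simple spectrum does not imply funny rank one, or even approximate transitivity. Every sufficiently high symmetric power of Chacon's transformation is a counterexample. The proof turns the canonical boundedness condition of Gao and Hill into an estimate for arbitrary finite sets of return times. With the same spacer mechanism we show that every ergodic transformation of zero entropy is Kakutani equivalent to one with minimal self-joinings of all orders.
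\end{abstract}
\maketitle

\section{Introduction}

Simple spectrum and MSJ (minimal self-joinings of all orders) are two properties for which the standard examples are of rank one. Every rank-one transformation has the first, and many have the second (cf.\ \cite{Fe97} \cite{GH} \cite{JRS} \cite{Ru}). In this paper we ask how much of the rank-one structure is forced by either property. All transformations are invertible and preserve a nonatomic standard probability measure.

Del Junco \cite{dJ77} showed that simple spectrum does not imply rank one. Thouvenot proposed the weaker notion of \emph{funny rank one}, in which the levels of a tower are indexed by an arbitrary finite set of integers. It still implies simple spectrum, and it includes transformations that are not loosely Bernoulli \cite{Fe85}. Weaker again is the property AT (approximate transitivity), introduced by Connes and Woods \cite{CW} to characterize the flows of weights of ITPFI factors.

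It has been an open problem whether simple spectrum implies funny rank one, or at least AT (cf.\ \cite{AL11} \cite{Fe97}). Dooley and Quas \cite{DQ} found a zero entropy transformation that is not AT. El Abdalaoui and Lema\'nczyk \cite{AL10} gave further examples, all with a Lebesgue component in the spectrum. In \cite{AL11} they found actions of certain torsion abelian groups that have simple spectrum and are not AT. Our first main result answers both questions for $\Z$-actions. We write $T^{\times d}$ for the $d$-th Cartesian power of $T$, and $T^{\odot d}$ for its factor given by the sets invariant under permutations of the coordinates.

\begin{theorem}\label{main1}
Let $T$ be Chacon's transformation and let $d\geq 1100$. Then $T^{\odot d}$ is weakly mixing and has simple singular spectrum, but it is not AT. In particular, it is not of funny rank one.
\end{theorem}

The simplicity of this spectrum is due to Ageev \cite{Ag}. What is new is the failure of AT, which holds in the following more general form. The property AT($r$) is a weakening of AT that follows from funny rank at most $r$.

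\begin{theorem}\label{main2}
Let $T$ be a canonically bounded rank-one transformation. For all sufficiently large $d$, neither $T^{\times d}$ nor $T^{\odot d}$ is AT($r$) for any $r$.
\end{theorem}

Canonical boundedness was introduced by Gao and Hill \cite{GH}, who proved that it characterizes trivial centralizer among bounded rank-one transformations. Their argument, which develops that of del Junco \cite{dJ78}, rests on the following observation. Two copies of a block that are followed by different numbers of spacers cannot both stay aligned with a given pattern, and canonical boundedness supplies such copies at every scale. We use the different scales as successive random trials.

Our second main result applies the observation to transformations that have no rank-one structure to begin with.

\begin{theorem}\label{main3}
Let $T$ be ergodic with zero entropy and let $\epsilon>0$. There is a transformation with MSJ that induces $T$ on a set of measure greater than $1-\epsilon$.
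\end{theorem}

Rank-one transformations all lie in a single Kakutani equivalence class, and there are uncountably many other classes of zero entropy \cite{ORW}. It was known that every class contains a mixing transformation \cite{FO} and one with Lebesgue maximal spectral type \cite{dlR}. We know of no corresponding result for MSJ or primeness, although Weiss \cite{We} proved a topological relative of Theorem \ref{main3}: ergodic zero entropy transformations have doubly minimal models.

MSJ implies primeness \cite{Ru}. By the theorems of Abramov and Sinai, a class of positive entropy contains no prime transformation. We therefore obtain a characterization.

\begin{corollary}
For an ergodic transformation $T$ the following are equivalent:
\begin{enumerate}
\item $T$ has zero entropy.
\item $T$ is Kakutani equivalent to a transformation with MSJ.
\item $T$ is Kakutani equivalent to a prime transformation.
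\end{enumerate}
\end{corollary}

Section 2 collects the definitions. Theorems \ref{main2} and \ref{main1} are proved in Section 3, and Theorem \ref{main3} in Section 4. These two sections can be read independently. Section 5 contains some remarks and questions.

\section{Preliminaries}

We use the cutting and stacking description of a rank-one transformation $T$ on $(X,\mu)$, with cutting parameter $(q_m)$ and spacer parameter $(a_{m,i})$, $0<i<q_m$. The stage-$m$ tower has base $B_m$ and height $h_m$, where $h_0=1$. It is cut into $q_m\geq2$ columns of equal width. These are stacked, with $a_{m,i}$ spacers between the $i$-th and the next, to form the stage-$(m+1)$ tower. The copies of the stage-$m$ tower inside later towers are called \emph{$m$-blocks}. No spacers are added at the bottom or the top, so every later tower begins and ends with an $m$-block.

By Theorems 1.1 and 1.2 of \cite{GH}, the following agrees with the original definition of canonical boundedness. It is the only form we use.

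\begin{definition}\label{cb}
A rank-one transformation is \emph{canonically bounded} if it has bounded cutting and spacer parameters and there is $k\geq1$ such that, for every $m$, the numbers $a_{n,i}$ with $m\leq n<m+k$ are not all equal.
\end{definition}

Chacon's transformation has $q_m=3$, $a_{m,1}=0$ and $a_{m,2}=1$, so it satisfies the definition with $k=1$. It is weakly mixing and, like every rank-one transformation, has simple spectrum (cf.\ \cite{Fe97}).

\begin{definition}
Let $S$ be a transformation and let $r\geq1$.

(a) $S$ has \emph{funny rank at most $r$} if the following holds for every finite partition and every $\eta>0$. There are sets $E_1,\dots,E_r$ and finite sets $\Lambda_1,\dots,\Lambda_r\subseteq\Z$ such that the sets $S^jE_l$, $j\in\Lambda_l$, are disjoint and every atom of the partition is within $\eta$ in measure of a union of them.

(b) $S$ is \emph{AT($r$)} if the following holds for all nonnegative $f_1,\dots,f_K\in L^1$ and every $\eta>0$. There are nonnegative $g_1,\dots,g_r\in L^1$ such that each $f_i$ is within $\eta$ in $L^1$ of a finite linear combination, with nonnegative coefficients, of the functions $g_l\circ S^{-j}$.
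\end{definition}

Funny rank one and AT are the cases $r=1$. Approximation by simple functions shows that (a) implies (b).

An \emph{$r$-fold self-joining} of $(Y,\nu,S)$ is an $S^{\times r}$-invariant measure on $Y^r$ with all marginals equal to $\nu$. An \emph{off-diagonal} is the image of $\nu$ under a map $y\mapsto(S^{t_1}y,\dots,S^{t_s}y)$, $s\geq1$. We say that $S$ has \emph{MSJ} if every ergodic self-joining, of any order, is a product of off-diagonals. Two transformations are \emph{Kakutani equivalent} if they have isomorphic induced maps.

Besides the Shannon--McMillan theorem and Abramov's formula, Section 4 uses two standard facts.
\begin{itemize}
\item For an ergodic transformation and any $q\geq1$, there is a set whose first return time takes only the values $q$ and $q+1$ \cite{Al}.
\item Suppose $\Sigma$ is a function of $N$ independent random variables and changes by at most $b$ when one of them is changed. Then $|\Sigma-\mathbb E\Sigma|>u$ with probability at most $2\exp(-2u^2/(Nb^2))$ \cite{Mc}.
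\end{itemize}

\section{Simple spectrum without funny rank one}

We first outline the argument. If a transformation is AT, a given set can be essentially covered by translates of one small set, each translate lying mostly inside it. If $|\Lambda|$ translates are used, the small set must have measure at least of order $|\Lambda|^{-1}$. This counting obstruction is due to Dooley and Quas \cite{DQ}. We will show that for a canonically bounded $T$ the small set has measure at most of order $|\Lambda|^{-\gamma}$, where $\gamma>0$ does not depend on $\Lambda$. Passing to the $d$-th power multiplies $\gamma$ by $d$.

Fix a canonically bounded $T$ and a number $k$ as in Definition \ref{cb}. Let $Q$ be the maximum of the $q_m$, and let $\rho$ be an integer with $h_{m+1}\leq\rho h_m$ for all $m$. Choose $N$ so that $h_N$ exceeds every $a_{m,i}$, and put
\[
A=B_N,\qquad c=Q^{-(k+2)},\qquad L=2\rho^{k+2},\qquad \gamma=\frac{c}{4\log L}.
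\]
For $m\geq N$, each level of the stage-$m$ tower is contained in $A$ or disjoint from $A$. Two levels contained in $A$ are at least $h_N$ apart. For an integer $t\neq0$, let $m(t)$ be the least $m$ with $h_m\geq|t|$.

\subsection{Bad levels}
Our first lemma is the observation of Gao and Hill in the form we need.

\begin{lemma}\label{bad}
Suppose $m=m(t)\geq N+2$. Every level $Z$ of the stage-$(m-2)$ tower contains a level $Z'$ of the stage-$(m+k)$ tower such that $T^tZ'\cap A=\emptyset$. Moreover, $\mu(Z')\geq c\mu(Z)$.
\end{lemma}

\begin{proof}
The stage-$(m+k)$ tower is a stack of $m$-blocks. Every $a_{n,i}$ with $m\leq n<m+k$ occurs as the number of spacers at a junction of two consecutive $m$-blocks. So there are two junctions with different numbers of spacers, say $a$ and $a'$. Let $Z=T^pB_{m-2}$, and note that
\[
h_{m-2}+h_N\leq h_{m-1}<|t|\leq h_m .
\]

Suppose $t>0$. At the junction with $a$ spacers, take the copy of $Z$ in the top $(m-2)$-block of the lower $m$-block. It is at height $h_m-h_{m-2}+p$ in that $m$-block. The map $T^t$ sends it to height $p+t-h_{m-2}-a$ in the upper $m$-block. By the displayed inequalities this number does lie in $[0,h_m)$. At the other junction the same calculation gives $p+t-h_{m-2}-a'$. Since $0<|a-a'|<h_N$, at least one of these two levels is disjoint from $A$.

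If $t<0$, take instead the copy of $Z$ in the bottom $(m-2)$-block of the upper $m$-block. It is sent to height $p+t+h_m+a\in[0,h_m)$ in the lower one, and we conclude in the same way.

Finally, $Z$ consists of $q_{m-2}\cdots q_{m+k-1}\leq Q^{k+2}$ levels of the stage-$(m+k)$ tower.
\end{proof}

\begin{lemma}\label{trials}
Suppose $m(t_1)\geq N+2$ and $m(t_{i+1})\geq m(t_i)+k+2$ for $1\leq i<J$. Let $F$ be the set of $x\in A$ such that $T^{t_i}x\notin A$ for at most $cJ/4$ indices $i\leq J$. Then $\mu(F)\leq e^{-cJ/4}$.
\end{lemma}

\begin{proof}
Let $\mathcal F_i$ be the partition of $A$ into levels of the stage-$(m(t_i)-2)$ tower. Let $G_i$ be the union, over $Z\in\mathcal F_i$, of the levels $Z'$ given by Lemma \ref{bad} for $t_i$. Then $G_i$ has conditional measure at least $c$ in every atom of $\mathcal F_i$. By the spacing of the $m(t_i)$, the sets $G_1,\dots,G_{i-1}$ are unions of atoms of $\mathcal F_i$. Conditioning successively on $\mathcal F_J,\dots,\mathcal F_1$, we get
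\[
\int_A\exp\Big(-\sum_{i\leq J}1_{G_i}\Big)\,d\mu\leq\big(1-c(1-e^{-1})\big)^J\leq e^{-cJ/2}.
\]
On $F$ the integrand is at least $e^{-cJ/4}$.
\end{proof}

\subsection{Arbitrary sets of times}
The next lemma shows that every large finite set of integers involves many scales.

\begin{lemma}\label{scales}
Let $\Lambda\subseteq\Z$ be finite with $\log_L|\Lambda|>N+2$. There are $j_0\in\Lambda$, an integer $J\geq\log_L|\Lambda|-N-2$, and $t_1,\dots,t_J\in\Lambda-j_0$ satisfying the hypothesis of Lemma \ref{trials}.
\end{lemma}

\begin{proof}
Put $\Lambda_0=\Lambda$. If $\Lambda_i$ has diameter $\Delta_i>0$, divide its convex hull into $L$ closed intervals of equal length. Let $\Lambda_{i+1}$ be the part of $\Lambda_i$ in an interval containing the most points. Then $|\Lambda_{i+1}|\geq|\Lambda_i|/L$ and $\Delta_{i+1}\leq\Delta_i/L$. The process stops at a singleton $\{j_0\}$ after $J'\geq\log_L|\Lambda|$ steps.

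For each $i<J'$, an extreme point of $\Lambda_i$ is at distance between $\Delta_i/2$ and $\Delta_i$ from $j_0$. This gives $J'$ nonzero elements of $\Lambda-j_0$. List them by increasing absolute value. Consecutive ones $t,t'$ satisfy
\[
|t'|\geq (L/2)|t|=\rho^{k+2}|t|>\rho^{k+1}h_{m(t)}\geq h_{m(t)+k+1},
\]
so $m(t')\geq m(t)+k+2$. It remains to discard the first $N+2$ of them.
\end{proof}

We can now prove the main estimate. Put $C=e^{c(N+2)/4}$ and $\epsilon=c/10$.

\begin{proposition}\label{estimate}
Let $d\geq1$ and $S=T^{\times d}$. Let $g$ be a probability density on $X^d$, and let $\Lambda\subseteq\Z$ be a nonempty finite set such that
\[
\int_{S^{-j}(A^d)}g\,d\mu^d\geq1-\epsilon\qquad\text{for all }j\in\Lambda .
\]
Then there is $E\subseteq X^d$ with $\int_Eg\,d\mu^d\geq1/2$ and $\mu^d(E)\leq C^d|\Lambda|^{-\gamma d}$.
\end{proposition}

\begin{proof}
If $\log_L|\Lambda|\leq N+2$, then $C|\Lambda|^{-\gamma}\geq1$ and we take $E=X^d$. Otherwise take $j_0,t_1,\dots,t_J$ from Lemma \ref{scales} and $F$ from Lemma \ref{trials}. Put $E=S^{-j_0}(F^d)$. The bound on $\mu^d(E)$ follows from $\mu(F)\leq e^{-cJ/4}\leq C|\Lambda|^{-\gamma}$.

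Let $y$ be a random point with density $g$. If $y\notin E$, then either $S^{j_0}y\notin A^d$, or $S^{j_0+t_i}y\notin A^d$ for more than $cJ/4$ indices $i$. The first event has probability at most $\epsilon$. By Markov's inequality the second has probability at most $4\epsilon/c$. The sum of these is at most $1/2$.
\end{proof}

\subsection{Failure of approximate transitivity}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $d\geq2/\gamma$, and write $S=T^{\times d}$, $\nu=\mu^d$ and $\alpha=\nu(A^d)$. Suppose that $T^{\times d}$ or $T^{\odot d}$ is AT($r$). Let $K$ be large, and partition $A^d$ into symmetric sets $D_1,\dots,D_K$ of measure $\alpha/K$. In either case there are probability densities $g_1,\dots,g_r$ on $X^d$ and finite sums
\[
u_i=\sum_{l,j}b_{i,l,j}\,g_l\circ S^{-j},\qquad b_{i,l,j}\geq0,
\]
such that $\|u_i-1_{D_i}\|_1\leq\epsilon\alpha/(4K)$ for each $i$.

Call a term $(i,l,j)$ of these sums \emph{good} if $g_l\circ S^{-j}$ gives mass at least $1-\epsilon$ to $D_i$. The integral of $u_i$ outside $D_i$ is at most $\epsilon\alpha/(4K)$. Hence the coefficients of all the terms that are not good add up to at most $\alpha/4$. All the coefficients add up to at least $(1-\epsilon/4)\alpha$, so the good ones add up to at least $\alpha/2$.

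Let $\Lambda_l$ be the set of $j$ such that $(i,l,j)$ is good for some $i$. If $\Lambda_l\neq\emptyset$, we have two sets that each carry at least half the mass of $g_l$. One is a translate of some $D_i$ and has measure at most $1/K$. The other comes from Proposition \ref{estimate} and has measure at most $C^d|\Lambda_l|^{-2}$. Let $E_l$ be the one of smaller measure. Taking the geometric mean of the two bounds gives
\[
|\Lambda_l|\,\nu(E_l)\leq(C^d/K)^{1/2}.
\]

Thus $Z=\bigcup_l\bigcup_{j\in\Lambda_l}S^jE_l$ has measure at most $r(C^d/K)^{1/2}$. Every good term gives at least half of its mass to $Z$. Since $\|\sum_iu_i-1_{A^d}\|_1\leq\epsilon\alpha/4\leq\alpha/8$, we obtain
\[
\frac\alpha4\leq\int_Z\sum_iu_i\,d\nu\leq r\Big(\frac{C^d}{K}\Big)^{1/2}+\frac\alpha8 .
\]
This is false for large $K$.
\end{proof}

\subsection{Chacon's transformation}
Now let $T$ be Chacon's transformation and let $U$ be its Koopman operator. Prikhod'ko and Ryzhikov \cite{PR} showed that for each $s\geq1$ the operator
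\[
P_s(U)=\frac{(3^s-1)(U+U^{-1})+2(3^s+1)I}{4\cdot3^s}
\]
is a weak limit of powers of $U$. The next proposition is known \cite{Ag} \cite{PR}. We include its derivation from these limits for the reader's convenience.

\begin{proposition}\label{ageev}
For every $d$, $T^{\odot d}$ has simple singular spectrum.
\end{proposition}

\begin{proof}
Represent $U$ as multiplication by $z$ on $L^2(\sigma)$, where $\sigma$ is a measure on the unit circle whose only atom is at $1$. The Koopman operator of $T^{\odot d}$ is then multiplication by $\pi(z)=z_1\cdots z_d$ on the symmetric functions in $L^2(\sigma^d)$. For simplicity of the spectrum, it suffices to show that on a conull set $\pi(z)$ determines $z$ up to a permutation.

If $U^{n_j}\to P_s(U)$ weakly, then $\pi^{n_j}\to\prod_iP_s(z_i)$ weak$^*$ in $L^\infty(\sigma^d)$. So this product agrees almost everywhere with a function of $\pi$. Up to a constant factor it equals $\prod_i(\operatorname{Re}z_i+b_s)$, where the numbers $b_s=(3^s+1)/(3^s-1)$ are distinct. Hence, on a conull set, $\pi(z)$ determines the polynomial $\prod_i(\operatorname{Re}z_i+b)$, and with it the multiset $\{\operatorname{Re}z_i\}$.

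Suppose $z,z'$ lie in this set and $\pi(z)=\pi(z')$. After a permutation, $z_i'\in\{z_i,\bar z_i\}$ for all $i$. Let $H=\{i:z_i'\neq z_i\}$. Then $\prod_{i\in H}z_i^2=1$, and $z_i\neq1$ for $i\in H$. For each nonempty $H$ these conditions define a null set of $z$, which we remove. This proves simplicity.

By the Riemann--Lebesgue lemma, the limit of $\pi^{n_j}$ vanishes on the absolutely continuous part of the spectrum. But $P_s$ has no zeros on the circle, so the spectrum is singular.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Since $T$ is weakly mixing, so is $T^{\odot d}$. Its spectrum is given by Proposition \ref{ageev}. We may take $Q=3$, $k=1$ and $\rho=4$, so that $c=1/27$ and $L=128$. Then $2/\gamma=216\log128<1100$, and the proof of Theorem \ref{main2} applies.
\end{proof}

\section{Minimal self-joinings in every zero entropy class}

In this section we prove Theorem \ref{main3}. Fix an ergodic $(X,\mu,T)$ of zero entropy and $\epsilon>0$.

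We cut the orbits of $T$ into a hierarchy of blocks and give each block one spacer, placed at random before or after it. Random spacers go back to Ornstein \cite{Or}. Zero entropy leaves so few kinds of blocks that a single choice works for all overlaps at once. In a self-joining, each relative position of two different blocks then occurs about equally often with and without a discrepancy of one spacer. As in the proof of del Junco, Rahe and Swanson \cite{JRS} for Chacon's transformation, this makes the joining invariant under a shift of one coordinate.

\subsection{The construction}
Fix increasing finite partitions $\mathcal P_n$ of $X$ that together separate points. We will choose integers $q_n\geq2^n$, with $q_1>2/\epsilon$, and sets $X=C_0\supseteq C_1\supseteq\cdots$. Under the map induced on $C_{n-1}$, the first return time to $C_n$ will be $q_n$ or $q_n+1$. The visits to $C_n$ cut almost every orbit into \emph{$n$-blocks}, each consisting of $q_n$ or $q_n+1$ consecutive $(n-1)$-blocks. Note that $\mu(C_n)\leq\mu(C_{n-1})/q_n$.

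We define the \emph{type} of a block inductively. All $0$-blocks have the same type. Let $\mathcal Q_n$ be the finite partition of $C_{n-1}$ that records the type and the $\mathcal P_n$-name of the $(n-1)$-block beginning at a point. The type of an $n$-block is the sequence of atoms of $\mathcal Q_n$ along its $(n-1)$-blocks.

For $n\geq2$, an \emph{$n$-label} is a pair $(w,i)$, where $w$ is a type of $n$-blocks and $i$ is the index of one of its $(n-1)$-blocks. We will choose a bit $\xi(w,i)\in\{0,1\}$ for every label.

A \emph{padded} $1$-block is just a $1$-block. A padded $n$-block of type $w$ is a concatenation of \emph{slots}. The $i$-th slot consists of the $i$-th padded $(n-1)$-block and one new spacer. The spacer comes last if $\xi(w,i)=0$ and first if $\xi(w,i)=1$. The positions of the slots do not depend on the bits.

Inserting all these spacers into the orbits of $T$ adds a set of measure $\sum_{n\geq1}\mu(C_n)\leq2/q_1<\epsilon$. After normalization we obtain an ergodic tower $(Y,\nu,S)$ over $T$. It induces $T$ on $X$, and $\nu(X)>1-\epsilon$.

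Let $Y_n$ be the union of the padded $n$-blocks. These sets increase to $Y$, up to a null set. A point $y\in Y_n$ lies in a padded $n$-block of some type $w$, at some position $p_n(y)$. For $n\geq2$ it lies in some slot $i$ of that block, and we put $\ell_n(y)=(w,i)$. Let $\mathcal R_n$ be the finite partition of $Y_n$ according to type and position, with $Y\setminus Y_n$ as an extra atom. The partitions $\mathcal R_n$ increase. They separate points, after we discard an invariant null set, because the $\mathcal P_n$ do.

\begin{lemma}\label{same}
If $\ell_n(y)=\ell_n(y')$ for all large $n$, then $y'=S^ty$ for some $t\in\Z$.
\end{lemma}

\begin{proof}
Suppose $y,y'\in Y_{n-1}$ have the same $n$-label. Then their padded $(n-1)$-blocks begin at the same position in their padded $n$-blocks. So $t=p_n(y')-p_n(y)$ is independent of $n$ for large $n$. For these $n$, the points $S^ty$ and $y'$ lie in the same atom of $\mathcal R_n$.
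\end{proof}

\subsection{Choosing the spacers}
Let $r\geq2$, and write $y=(y_1,\dots,y_r)$ for points of $Y^r$. An \emph{$n$-segment} is a maximal piece of an $S^{\times r}$-orbit along which every coordinate stays within a single padded $n$-block. The $n$-segments partition $Y_n^r$. Put
\[
D_n=\{y\in Y_n^r:\ell_n(y_1)\neq\ell_n(y_a)\text{ for all }a\geq2\}.
\]
For $F\colon Y^r\to\{0,1\}$ define
\[
\Phi_{n,F}(y)=\begin{cases}
F(y)&\text{if $y\in D_n$ and $\xi(\ell_n(y_1))=0$,}\\
-F(Sy_1,y_2,\dots,y_r)&\text{if $y\in D_n$ and $\xi(\ell_n(y_1))=1$,}\\
0&\text{if $y\notin D_n$.}
\end{cases}
\]

\begin{lemma}\label{choice}
The $q_n$, the $C_n$ and the bits can be chosen so that the following hold for all $n\geq2$.
\begin{enumerate}
\item Each level set of $\ell_n$ has measure at most $2^{-n}$.
\item Let $2\leq r\leq n$ and let $F\colon Y^r\to\{0,1\}$ be $\mathcal R_{n-1}^r$-measurable. For every $r$-fold self-joining $\lambda$ of $S$ and every measurable union $\Omega$ of $n$-segments,
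\[
\Big|\int_\Omega\Phi_{n,F}\,d\lambda\Big|\leq3r2^{-n}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose the choices have been made through stage $n-1$. This fixes $\mathcal Q_n$, the set indexing the atoms of $\mathcal R_{n-1}$, and the maximal length $h$ of a slot at stage $n$. Put
\[
\kappa=\frac{4^{-n}}{4n^3h^2},\qquad\delta=\min\Big(\frac{\kappa}{2n},\frac{2^{-n}}{h}\Big).
\]
We will take $q=q_n$ large, and in particular $q\geq2^nh$. A level set of $\ell_n$ has measure at most $h\mu(C_n)\leq h/q$, so (1) holds.

The map induced on $C_{n-1}$ has zero entropy. Hence for large $q$ there are at most $e^{\delta q}$ $\mathcal Q_n$-names, indexed by $[-q,q]$, that account for all of $C_{n-1}$ except a set of measure at most $\delta$. Choose $C_n$ with return times $q$ and $q+1$. Call a type of $n$-blocks \emph{common} if it is a subword of one of these names. There are at most $2(2q+1)e^{\delta q}$ common types. In an $n$-block of any other type, every $(n-1)$-block begins in the exceptional set. So the padded $n$-blocks of the other types have total measure at most $h\delta\leq2^{-n}$.

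Choose the bits of the $n$-labels independently and uniformly. Fix $r$, $F$, common types $w_1,\dots,w_r$, and relative positions for $r$ overlapping padded blocks of these types. Let $\Sigma$ be the sum of $\Phi_{n,F}$ along the resulting $n$-segment, omitting the times at which $y_1$ is the last point of its slot. It is determined by these data and the bits.

\emph{Claim:} $\mathbb E\Sigma=0$.

\emph{Proof:} Whether a given time belongs to $D_n$ does not depend on the bits. Consider such a time, with $y_1$ at position $e$ in its slot, and let $\xi$ be the bit of that slot. If $\xi=0$, then $y_1$ is at position $e$ in the padded $(n-1)$-block of the slot. If $\xi=1$, then $Sy_1$ is at that position. So the term equals $1-2\xi$ times a value of $F$ whose first argument lies in an atom of $\mathcal R_{n-1}$ not depending on the bits. The atoms of the other arguments depend only on the bits of $\ell_n(y_2),\dots,\ell_n(y_r)$. These labels differ from $\ell_n(y_1)$, so the term has mean zero. This proves the claim.

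The sum $\Sigma$ involves at most $r(q+1)\leq2nq$ bits. Changing one bit affects at most $rh$ terms, and so changes $\Sigma$ by at most $2nh$. Therefore
\[
\mathbb P(|\Sigma|>2^{-n}q)\leq2e^{-\kappa q}.
\]
The number of pairs $(r,F)$ does not depend on $q$. The number of choices of common types and relative positions is at most a polynomial in $q$ times $e^{n\delta q}\leq e^{\kappa q/2}$. So for large $q$ we can fix bits for which $|\Sigma|\leq2^{-n}q$ in every case.

We now verify (2), whatever choices are made at later stages. At the initial point of an $n$-segment, some coordinate begins a padded $n$-block. The initial points therefore have $\lambda$-measure at most $r\mu(C_n)\leq r/q$. By invariance of $\lambda$, the integral over a union of segments is the integral, over their initial points, of the sums along the segments. Thus the terms counted in the sums $\Sigma$ contribute at most $r2^{-n}$ in absolute value.

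The remaining points are of two kinds. Those with a coordinate in a block that is not common have measure at most $r2^{-n}$. Those with $y_1$ last in its slot have measure at most $\mu(C_{n-1})\leq2^{1-n}$. The total is at most $3r2^{-n}$.
\end{proof}

\subsection{The self-joinings}
Fix choices as in Lemma \ref{choice}.

\begin{proposition}\label{split}
Let $\lambda$ be an ergodic $r$-fold self-joining of $S$ such that $b=\lambda(\limsup_nD_n)>0$. Then $\lambda$ is the product of $\nu$ and its marginal on the last $r-1$ coordinates.
\end{proposition}

\begin{proof}
Let $V=S\times\mathrm{id}\times\dots\times\mathrm{id}$. Since $S$ is ergodic, it suffices to show that $V_*\lambda=\lambda$. Suppose not. Both measures are ergodic for $S^{\times r}$, so they are mutually singular. Hence there are $M\geq r$ and an $\mathcal R_M^r$-measurable $F\colon Y^r\to\{0,1\}$ with
\[
\int(1-F)\,d\lambda<\frac b{10},\qquad\int F\circ V\,d\lambda<\frac b{10}.
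\]
Increase $M$ so that $\sum_{n>M}3r2^{-n}<b/10$. Then choose $M'$ so that $D=\bigcup_{M<n\leq M'}D_n$ has measure greater than $9b/10$.

For $M<n\leq M'$ put $\Omega_n=Y_n^r\setminus\bigcup_{n<m\leq M'}D_m$. Along an $n$-segment the labels of all later stages are constant, so $\Omega_n$ is a union of $n$-segments. The sets $\Omega_n\cap D_n$ partition $D$. For $i=0,1$ let $D^i$ be the union over $n$ of the parts of $\Omega_n\cap D_n$ on which $\xi(\ell_n(y_1))=i$. Summing Lemma \ref{choice}(2) over $n$ gives
\[
\Big|\int_{D^0}F\,d\lambda-\int_{D^1}F\circ V\,d\lambda\Big|<\frac b{10}.
\]
The same inequality with the constant function $1$ in place of $F$ gives $\lambda(D^0)>4b/10$. So the first integral above exceeds $3b/10$, while the second is less than $b/10$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Let $\lambda$ be an ergodic $2$-fold self-joining of $S$. If $\lambda(\limsup_nD_n)>0$, then $\lambda=\nu\times\nu$ by Proposition \ref{split}. Otherwise, Lemma \ref{same} shows that almost every pair has the form $(y,S^ty)$. By ergodicity $t$ is constant, and $\lambda$ is an off-diagonal.

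Now let $\lambda$ be an ergodic self-joining of any order. Each pair of coordinates is either independent or related by a power of $S$. Keeping one coordinate from each related group, we may assume that the coordinates are pairwise independent, and we must show that $\lambda=\nu^r$. By Lemma \ref{choice}(1), two independent coordinates have the same $n$-label with probability at most $2^{-n}$. Hence $\lambda(D_n)\to1$. Proposition \ref{split} splits off the first coordinate, and induction on $r$ finishes the proof.
\end{proof}

\section{Concluding remarks}

Among bounded rank-one transformations, the estimate of Proposition \ref{estimate} characterizes canonical boundedness. Indeed, Gao and Hill \cite{GH} show that the other ones are rigid. For a rigid $T$, any set $A$ of positive measure and any $\epsilon>0$, the density $1_A/\mu(A)$ satisfies the hypothesis with $d=1$ for arbitrarily large sets $\Lambda$. But every set carrying half of its mass has measure at least $\mu(A)/2$.

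The number $1100$ in Theorem \ref{main1} is only what our constants give. We do not know whether the symmetric square of Chacon's transformation is of funny rank one. Our results also leave open whether AT implies simple spectrum, and whether every Kakutani class of zero entropy contains a transformation with simple spectrum.

\end{document}
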